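\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\renewcommand{\Re}{\mathrm{Re}\,}

\title{Complete loss of Sobolev regularity for the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For any $q<2$, we construct a compactly supported vorticity in $W^{1,q}(\R^2)$ whose evolution by the unforced Euler equations is unique and lies in no Sobolev space of positive order at any positive time. Only a logarithmic modulus of continuity in $L^1$ survives. The proof carries over to the nonlinear equation a scheme of Jabin for prescribed velocity fields, in which twists alternate with changes of orientation. Here the twist is produced by a circular vortex, and the changes of orientation by a packet of Kelvin waves on its boundary.
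\end{abstract}

\noindent{\bf MSC subject classifications:} 35Q31, 76B03, 76B47, 35B65, 37N10.

\section{Introduction}
We consider the incompressible Euler equations in the plane, written for the vorticity,
\begin{equation}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \omega(t=0)=\omega_0.\label{euler}
\end{equation}
If $\omega_0$ is compactly supported and belongs to $W^{1,q}$ with $q>2$, then $u$ is Lipschitz and the solution keeps its regularity for all times, see \cite{MB}. If $\omega_0$ is bounded and has some fractional Sobolev regularity, then the exponent may deteriorate in time but it stays positive \cite{BC}.

Much less is known for unbounded vorticities, such as those in $W^{1,q}$ with $q<2$ or in $H^\beta$ with $\beta<1$. The velocity is then only known to be Sobolev, and the available estimates are those of the linear theory \cite{DL,CD,BN}. They propagate a power of the logarithm of a derivative and nothing more.

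For a {\em prescribed} velocity field this cannot be improved. Jabin \cite{Ja} built a divergence free Sobolev field whose flow is not Sobolev, and Alberti, Crippa and Mazzucato \cite{ACM} built one which instantly destroys all the fractional regularity of a transported density. Those fields are designed freely and do not solve \eqref{euler}.

It is thus natural to ask whether the coupling $u=K*\omega$ protects some fractional regularity. The known examples lose only part of it. Strong ill-posedness for $\omega_0\in H^1$ is due to Bourgain and Li \cite{BL}, and Jeong \cite{Je} found bounded solutions which lose Sobolev regularity gradually. The closest result is that of C\'ordoba, Mart\'{\i}nez-Zoroa and O\.za\'nski \cite{CMO}: For $0<\beta<1$ there is $\omega_0\in H^\beta$ such that
\[
\omega(t)\notin H^{\beta'}\quad\mbox{for all } t>0 \mbox{ and } \beta'>\frac{(2-\beta)\,\beta}{2-\beta^2}.
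\]
We are not aware of an example in which every positive exponent is lost.

This article provides one. For a set $B\subset\R^2$, we measure regularity through
\[
\mm_B(f,\ell)=\sup_{|h|\leq\ell}\int_{B\cap(B-h)}|f(x+h)-f(x)|\,dx,\qquad \mm=\mm_{\R^2}.
\]
A compactly supported $f\in W^{s,p}$, with $0<s<1$ and $p\geq1$, satisfies $\mm(f,\ell)=O(\ell^s)$. Denote $Y=L^1\cap L^3(\R^2)$. By a weak solution we mean a distributional solution of \eqref{euler} in $L^\infty_{loc}([0,\infty),Y)$.

\begin{theorem}\label{main}
For any $1\leq q<2$, there exist $\gamma>0$ and a nonnegative, compactly supported $\omega_0\in W^{1,q}\cap Y$, smooth outside the origin, such that \eqref{euler} has exactly one weak solution. This solution belongs to $C([0,\infty),Y)$, is compactly supported at each time, and satisfies
\begin{equation}
\limsup_{\ell\to0}\ |\log\ell|^{\gamma}\;\mm(\omega(t),\ell)=+\infty\qquad\mbox{for every } t>0.\label{loss}
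\end{equation}
In particular $\omega(t)\notin W^{s,p}$ for all $t>0$, $s>0$ and $p\geq1$.
\end{theorem}

\begin{remark}
For $1<q<2$ one has $W^{1,q}\subset H^{2-2/q}$. The theorem hence gives, for every $\beta<1$, a datum in $H^\beta$ which leaves $H^{\beta'}$ for all $\beta'>0$. It is false for $q>2$. The case $q=2$ is not covered.
\end{remark}

\begin{remark}
The logarithmic scale in \eqref{loss} is the right one, since the estimates of \cite{CD,BN} bound $\mm(\omega(t),\ell)$ by some negative power of $|\log\ell|$. Our value of $\gamma$ is far from optimal.
\end{remark}

\begin{remark}
Uniqueness is a feature of our datum. Non-uniqueness for other vorticities in $L^1\cap L^p$ was recently announced in \cite{Co,HQSZ}. We obtain it from a very fast approximation by smooth data, a device close to the generic well-posedness result of Galeati \cite{Ga}.
\end{remark}

The same building block has a consequence for smooth solutions.

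\begin{theorem}\label{growth}
There exists a nonnegative $\omega_0\in C^\infty(\R^2)$, with all its derivatives in $L^1\cap L^\infty$, such that the solution of \eqref{euler} satisfies
\[
\limsup_{t\to\infty}\ t^{-N}\,\|\omega(t)\|_{H^s}=+\infty\qquad\mbox{for all } s>0 \mbox{ and } N>0.
\]
\end{theorem}

Faster rates are known for strong norms, such as the Lipschitz norm in a disk \cite{KS} or the $C^2$ norm on the torus \cite{Zl}. They come from a hyperbolic point, which strongly stretches only a very small area. The point of Theorem \ref{growth} is that $s$ is arbitrarily small. On the other hand its datum is not compactly supported, and the growth is only obtained along a sequence of times.

\bigskip

Our strategy is taken from \cite{Ja}. A twist around a center, left alone, separates particles linearly in time, and this is the mechanism behind \cite{CMO}. Jabin interrupts the twist many times by a step which randomizes the orientation of the separation, so that the gains {\em multiply}. The stretching is then exponential while the cost is polynomial, and a sum of rescaled copies gives the counterexample.

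Two obstacles appear for \eqref{euler}. The first is that nothing can be switched on or off, so the whole sequence of steps has to be stored in the initial datum. We let the twist be the flow around a circular patch. On the boundary of the patch we put a packet of Kelvin waves of very high frequency. A weak blob of vorticity, placed at the resonant radius, meets this packet periodically and is kicked each time. The wave is so small that it evolves linearly, whereas the blob follows a strongly chaotic standard map.

The second obstacle is that the steps cannot be drawn independently of the past, because all the vorticity acts at all times. We draw the {\em particle} at random instead. By incompressibility its phase at each kick has a bounded density, and this replaces the uniformly distributed orientation of \cite{Ja}. The argument tolerates errors which are only polynomially small, as it must since the blob is not passive.

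Several ingredients are classical. The control of a circular patch by its moment of inertia is from \cite{WP,SV}. The fact that all Kelvin waves have the same frequency in the frame of the patch is emphasized in \cite{BH}. For the standard map and its invariant cones away from a thin critical strip, see \cite{Ch,BXY}. The use of rotational symmetry to remove the strain at the origin is familiar from \cite{EJ}. The estimates we need on these points are proved below.

\section{Outline of the construction and proof of Theorem \ref{main}}\subsection{The building block and its two ingredients}
Everything depends on one large integer $n$, the number of kicks. Set
\begin{equation}
\kappa=n^4,\quad P=n^6,\quad Q=n^8,\quad J=n^{40},\quad M=4n^{200},\quad \delta=M^{-10},\quad T=\pi nM.\label{param}
\end{equation}
Constants $C$, and those implied by $\lesssim$ and $O(\cdot)$, never depend on $n$. We identify $\R^2$ with $\mathbb{C}$ and write $B_r=B(0,r)$. A function is called {\em symmetric} if it is invariant under the rotation by $\pi/2$.

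\begin{prop}\label{block}
For $n$ large, there exists a smooth symmetric $\omega_0^n$, supported in $B_2$ and equal to $1$ on $B_{1/2}$, with
\begin{equation}
0\leq\omega_0^n\leq1,\qquad \|\nabla^k\omega_0^n\|_{L^\infty}\leq C_k\,M^{10k},\label{cost}
\end{equation}
and with the following property. Let $V$ be a smooth divergence free field with $\|V(t)\|_{C^1(B_2)}\leq\delta$ for $t\leq T$. Let $\omega$ be a smooth, compactly supported solution on $[0,T]$ of
\begin{equation}
\partial_t\omega+(K*\omega+V)\cdot\nabla\omega=0,\qquad \omega(t=0)=\omega_0^n.\label{eulerV}
\end{equation}
Then for every integer $1\leq k\leq n$,
\begin{equation}
\mm_{B_2}(\omega(t),2^{-k})\geq M^{-17}\qquad\mbox{for all } t\in[\pi Mk,\ T].\label{gain}
\end{equation}
\end{prop}

All quantities here are powers of $n$ except the scale $2^{-k}$. The field $V$ will account for the other blocks.

We now describe the dynamics responsible for \eqref{gain}. Denote by $\BB_j$ the box $\{(\varphi,y):\ |\varphi|\leq jQ,\ |y|\leq jP\}$, and by $F$ the Fej\'er kernel
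\[
F(\sigma)=\sum_{|j|<J}c_j\,e^{2\pi ij\sigma},\qquad c_j=1-|j|/J.
\]
Since $0\leq F(\sigma)\leq\min(J,1/(4J\sigma^2))$ for $|\sigma|\leq1/2$, one has
\begin{equation}
\int_{-1/2}^{1/2}F\,d\sigma=1,\qquad\int_{-1/2}^{1/2}|\sigma|\,F\,d\sigma\leq n^{-30}.\label{fejer}
\end{equation}

\begin{defi}
A {\em kicked twist} is a system, posed for $\tau\in[0,n]$ and $(\varphi,y)\in\BB_4$, of the form
\begin{equation}
\frac{d\varphi}{d\tau}=y+R_1,\qquad \frac{dy}{d\tau}=-\kappa\,F(\tau-1/2)\,\sin\varphi+R_2,\label{twist}
\end{equation}
where $\varrho(\tau)=\|R(\tau,\cdot)\|_{C^1(\BB_4)}$ satisfies $\int_k^{k+1}\varrho\,d\tau\leq n^{-30}$ for $k=0,\dots,n-1$.
\end{defi}

Given a trajectory $(\varphi,y)$ and a second one $(\varphi+\Delta\varphi,y+\Delta y)$, we put
\[
\xi_k=\varphi(k)+\frac{y(k)}2,\qquad a_k=\Delta\varphi(k)-\frac{\Delta y(k)}2,\qquad b_k=\Delta\varphi(k)+\frac{\Delta y(k)}2.
\]
Up to small errors, $\xi_k$ is the phase at the next kick, while $a_k$ and $b_k$ are the differences of phase at the previous kick and at the next one. The first lemma says that separations are amplified backward in time.

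\begin{lemma}\label{stretch}
For $n$ large, every kicked twist has the following properties.
\begin{itemize}
\item[i.] A trajectory which meets $\BB_j$, $j\leq3$, stays in $\BB_{j+1}$ for all $\tau\in[0,n]$.
\item[ii.] Two trajectories in $\BB_4$ satisfy $|\Delta\varphi|+|\Delta y|\lesssim\kappa\,(|a_k|+|b_k|)$ on $[k,k+1]$.
\item[iii.] If moreover $|b_{k+1}|\leq|a_{k+1}|\leq n^{-10}$, then
\[
|b_k|\leq2\,|a_{k+1}|,\qquad \big|a_k+\kappa\cos(\xi_k)\,a_{k+1}\big|\leq C\,|a_{k+1}|.
\]
\end{itemize}
\end{lemma}

The second lemma realizes a kicked twist inside the Euler equations. Define $r_*$ by $r_*^{-2}=1-1/M$, so that $1+\frac1{2M}\leq r_*\leq1+\frac1M$. For $x=re^{i\theta}$, we use the moving coordinates
\begin{equation}
\tau=\frac t{\pi M},\qquad\varphi=M\theta-\frac{M-1}2\,t,\qquad y=\frac{\pi M^2}2\,\big(r^{-2}-r_*^{-2}\big).\label{coord}
\end{equation}
At each time they identify $\BB_4$ with a small curved rectangle in $B_2$, on which
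\begin{equation}
|r-r_*|\lesssim P/M^2,\qquad dx=\frac{r^4}{\pi M^3}\,d\varphi\,dy,\qquad1\leq r^4\leq2.\label{jac}
\end{equation}

\begin{lemma}\label{kelvin}
For $n$ large, there exists a smooth symmetric $\omega_0^n$, supported in $B_2$, equal to $1$ on $B_{1/2}$ and satisfying \eqref{cost}, such that
\begin{itemize}
\item[i.] In the coordinates \eqref{coord} at $t=0$, $\omega_0^n=\delta\,(4+y/P)/8$ on $\BB_2$.
\item[ii.] For any $V$ and $\omega$ as in Prop. \ref{block}, the equation $\dot X=(K*\omega+V)(t,X)$, written on $\BB_4$ in the coordinates \eqref{coord}, is a kicked twist.
\end{itemize}
\end{lemma}

\subsection{From Lemmas \ref{stretch} and \ref{kelvin} to Prop. \ref{block}}
As $\mm_{B_2}$ is nondecreasing in $\ell$, it is enough to fix $t\in[\pi M,T]$ and to prove \eqref{gain} for $k=\lfloor t/(\pi M)\rfloor$.

Pick a particle at random, uniformly for $dx$, among those which start in $\BB_1$. It stays in $\BB_2$. The flow preserves $dx$, so by \eqref{jac} the law of $(\varphi(j),y(j))$ has a density bounded by $C/(PQ)$, for every $j$. The subset of $\BB_2$ where $|\cos(\varphi+y/2)|<n^{-2}$ has area $O(n^{-2}PQ)$. Consequently
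\[
\mathbb{P}\big(|\cos\xi_j|<n^{-2}\ \mbox{for some } 0\leq j<n\big)\lesssim n^{-1}.
\]
Call the particle {\em good} if this event does not occur. For a good particle,
\[
\Lambda=\prod_{j=0}^{k-1}\kappa\,|\cos\xi_j|\in[n^{2k},\ n^{4k}].
\]
This range is covered by $O(n\log n)$ dyadic intervals. Hence there exist $\Lambda_0\geq 2^k$ and a set $\Gamma$ of good particles on which $\Lambda_0\leq\Lambda\leq2\Lambda_0$, with Lebesgue measure
\[
|\Gamma|\gtrsim\frac{PQ}{M^3\,n\log n}\geq M^{-3}.
\]

Fix a particle in $\Gamma$. We say that a second particle is a {\em partner} if, at time $\tau=k$,
\[
|b_k|\leq|a_k|,\qquad \frac{n^{-10}}4\leq\Lambda\,|a_k|\leq\frac{n^{-10}}2.
\]
By \eqref{jac}, the partners form a set of measure $\gtrsim n^{-20}\Lambda_0^{-2}M^{-3}$. They are in $\BB_3$ at time $k$, and so in $\BB_4$ at all times.

Recall that $\kappa|\cos\xi_j|\geq n^2$. Point $iii$ of Lemma \ref{stretch} gives, by descending induction on $j<k$,
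\[
|a_j|=\kappa\,|\cos\xi_j|\,\big(1+O(n^{-2})\big)\,|a_{j+1}|,\qquad|b_j|\leq|a_j|/2.
\]
Indeed any product of at most $n$ factors $1+O(n^{-2})$ lies in $[1/2,2]$, so the hypothesis $|a_j|\leq2\Lambda|a_k|\leq n^{-10}$ holds at each step. At $j=0$ we find
\[
|\Delta y(0)|=|b_0-a_0|\geq\frac{|a_0|}2\geq\frac{\Lambda\,|a_k|}4\geq\frac{n^{-10}}{16}.
\]
Both particles start in $\BB_2$. By point $i$ of Lemma \ref{kelvin}, the vorticities that they carry differ by at least $\delta\,n^{-16}/128$.

On the other hand, point $ii$ of Lemma \ref{stretch} shows that $|\Delta\varphi|+|\Delta y|\lesssim n^{-6}/\Lambda_0$ at time $t$. The physical distance between the two particles is then at most $1/\Lambda_0$. We integrate over $\Gamma$ and over the partners, using again that the flow preserves $dx$:
\[
\iint_{x,x'\in B_2,\ |x-x'|\leq1/\Lambda_0}|\omega(t,x)-\omega(t,x')|\,dx\,dx'\gtrsim n^{-36}\,M^{-16}\,\Lambda_0^{-2}.
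\]
The left-hand side is at most $\pi\Lambda_0^{-2}\,\mm_{B_2}(\omega(t),1/\Lambda_0)$. Since $1/\Lambda_0\leq2^{-k}$ and $n^{36}=o(M)$, this proves \eqref{gain}.

\subsection{From Prop. \ref{block} to Theorem \ref{main}}\label{glue}
{\bf Stability of smooth solutions.} Let $\bar\omega$ be a smooth, compactly supported solution of \eqref{euler}, and let $\omega$ be any weak solution. The difference $f=\omega-\bar\omega$ solves
\[
\partial_tf+u\cdot\nabla f=-(K*f)\cdot\nabla\bar\omega,\qquad u=K*\omega.
\]
The field $u$ is bounded, divergence free and in $L^\infty_tW^{1,3}_{loc}$, and $f\in L^\infty_tY$. The DiPerna--Lions theory \cite{DL} therefore applies, and bounds the $L^1$ and $L^3$ norms of $f(t)$ by those of $f(0)$ plus the time integral of those of the source. As $\|K*f\|_{L^\infty}\leq C\|f\|_Y$, Gronwall's lemma yields
\begin{equation}
\|\omega(t)-\bar\omega(t)\|_Y\leq\exp\Big(C\int_0^t\|\nabla\bar\omega\|_Y\,dt'\Big)\,\|\omega(0)-\bar\omega(0)\|_Y.\label{stab}
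\end{equation}

\noindent{\bf Adding one block.} Fix an integer $j\geq1$. Let $\omega_0^{(j-1)}$ be smooth, compactly supported, symmetric, and equal to a constant $2\Omega$ on some ball $B_{r_0}$, $r_0<1$. Define
\[
\omega_0^{(j)}=\omega_0^{(j-1)}+A\,\omega_0^n(x/\eps),\qquad A=\frac Tj,\qquad\eps=M^{-\alpha},\qquad\alpha=\frac{13\,q}{2-q}.
\]
This datum is again smooth, symmetric and constant near the origin. For $n$ large, $1\leq A\leq M^2$. By \eqref{cost}, the added term has norm $O(M^{12}\eps^{2/q-1})=O(M^{-1})$ in $W^{1,q}$ and $O(M^2\eps^{2/3})$ in $Y$. Both tend to $0$ as $n\to\infty$.

We claim that for $n$ large the corresponding solution satisfies
\begin{equation}
\mm\big(\omega^{(j)}(t),2^{-\sqrt n}\big)\geq M^{-2\alpha-17}\qquad\mbox{for all } t\in[1/j,\ j].\label{onestep}
\end{equation}
In the proof of this claim, constants may depend on $j$ and $\omega_0^{(j-1)}$.

Write $\omega^{(j)}=\omega^{out}+\omega^{in}$, where the two terms are the transports of $\omega_0^{(j-1)}$ and of the new block by the full flow. Both are symmetric and keep their $L^1$ and $L^\infty$ norms. Thus $K*\omega^{out}$ is bounded and log-Lipschitz uniformly in $n$, it vanishes at the origin, and $|K*\omega^{in}|\leq CA\eps$. It follows that, for a constant $C'$,
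\[
|K*\omega^{(j)}(t,x)|\leq C'\,|x|\log(e/|x|)\qquad\mbox{if } A\eps\leq|x|\leq1.
\]
Choose $r_1>0$ with $\log(e/r_1)>e^{C'j}\log(e/r_0)$, and take $n$ so large that $A\eps\leq r_1$. No particle starting outside $B_{r_0}$ can then enter $B_{r_1}$ before time $j$. Hence $\omega^{out}=2\Omega$ on $[0,j]\times B_{r_1}$.

The field $H=K*\omega^{out}-i\Omega x$ has no divergence and no curl in $B_{r_1}$. So $\bar H$ is holomorphic there, and it is bounded uniformly in $n$. The symmetry $H(t,ix)=iH(t,x)$ forces $\bar H$ to vanish to order $3$ at the origin. In particular $|H|\leq C|x|^3$ and $|\nabla H|\leq C|x|^2$ on $B_{r_1/2}$. Now set
\[
\omega(At,x)=A^{-1}\,\omega^{in}(t,\eps e^{i\Omega t}x),\qquad V(At,x)=(A\eps)^{-1}e^{-i\Omega t}\,H(t,\eps e^{i\Omega t}x).
\]
This pair solves \eqref{eulerV} on $[0,T]$, and $\|V\|_{C^1(B_2)}\leq C\eps^2\leq\delta$.

If $t\geq1/j$ then $At\geq\pi Mn/j^2$, so for $n$ large we may use \eqref{gain} with $k=\lceil\sqrt n\,\rceil$. Since $\omega^{out}$ is constant on $B_{2\eps}$,
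\[
\mm\big(\omega^{(j)}(t),\eps\,2^{-k}\big)\geq A\,\eps^2\,\mm_{B_2}\big(\omega(At),2^{-k}\big)\geq M^{-2\alpha-17},
\]
which implies \eqref{onestep}.

\medskip

\noindent{\bf Passing to the limit.} Start from $\omega_0^{(0)}=0$ and repeat this step with integers $n_1<n_2<\dots$ Denote by $M_j$ the value of $M$ at step $j$, and put $\ell_j=2^{-\sqrt{n_j}}$ and $\mu_j=M_j^{-2\alpha-17}$. Let $E_j\geq1$ be the exponential factor in \eqref{stab} for $\bar\omega=\omega^{(j)}$ and $t=j$. We take $n_j$ so large that
\begin{equation}
\|\omega_0^{(j)}-\omega_0^{(j-1)}\|_{W^{1,q}\cap Y}\leq2^{-j}\min_{1\leq i<j}\frac{\mu_i}{4E_i}\qquad(j\geq2).\label{tail}
\end{equation}
Then $\omega_0^{(j)}$ converges in $W^{1,q}\cap Y$ to some $\omega_0\geq0$, supported in $B_2$. The supports of the blocks shrink to the origin, so $\omega_0$ is smooth elsewhere.

By \eqref{stab} and \eqref{tail}, $\|\omega^{(j)}(t)-\omega^{(i)}(t)\|_Y\leq\mu_i/4$ for $j>i$ and $t\leq i$. The solutions therefore converge in $Y$, locally uniformly in time, and so do their velocities in $L^\infty$. The limit $\omega\in C([0,\infty),Y)$ is a weak solution. It is compactly supported at each time because the velocities are uniformly bounded.

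By \eqref{stab} again, any weak solution with datum $\omega_0$ is within $\mu_i/4$ of $\omega^{(i)}$ on $[0,i]$, for every $i$. It must coincide with $\omega$.

Finally, $|\mm(f,\ell)-\mm(g,\ell)|\leq2\|f-g\|_{L^1}$, so \eqref{onestep} gives
\[
\mm(\omega(t),\ell_i)\geq\mu_i/2\qquad\mbox{for all } t\in[1/i,\ i].
\]
Since $M_i$ is a constant multiple of $|\log\ell_i|^{400}$, we obtain \eqref{loss} with $\gamma=400\,(2\alpha+18)$. Theorem \ref{main} is proved.

\subsection{From Prop. \ref{block} to Theorem \ref{growth}}
This time the blocks are weak and far apart. Starting from $\omega_0^{(0)}=0$, put
\[
\omega_0^{(j)}=\omega_0^{(j-1)}+A\,\omega_0^n(x-x_j),\qquad A=M^{-11j},\qquad t_j=T/A.
\]
By \eqref{cost}, the new term tends to $0$ in $W^{j,1}\cap W^{j,\infty}$ as $n\to\infty$. We choose $n=n_j$ so large that this norm is at most $2^{-j}$ and that, with $\mu_j=AM^{-17}$,
\[
2^{n_j/j}\,\mu_j\geq t_j^{\,j}.
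\]
This is possible because $\mu_j^{-1}$ and $t_j$ are polynomial in $n$. We also impose \eqref{tail} in the norm of $Y$, with $E_i$ now computed at time $t_i$.

Then we choose $x_j$. The velocity is bounded independently of $x_j$. If $|x_j|$ is large enough, the transport of $\omega_0^{(j-1)}$ thus stays far from $B(x_j,2)$ up to time $t_j$, and the field that it induces there is at most $A\delta$ in $C^1$. After translating and rescaling time, Prop. \ref{block} gives $\mm_{B(x_j,2)}(\omega^{(j)}(t_j),2^{-n_j})\geq\mu_j$.

The data converge, with all derivatives, in $L^1\cap L^\infty$. By \eqref{stab}, the solution $\omega$ issued from their limit satisfies the same lower bound with $\mu_j/2$. For $0<s\leq1$ and a ball $B$ of radius $2$, one has $\mm_B(f,\ell)\leq C\ell^s\|f\|_{H^s}$. Therefore $\|\omega(t_j)\|_{H^s}\gtrsim t_j^{\,j}$ as soon as $j\geq1/s$, which proves Theorem \ref{growth}.

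\bigskip

$\bullet$ {\bf Final remark.} In Section \ref{glue} one may use an exponent $q_j\uparrow2$ at step $j$, and take $n_j$ so large that $\mu_j\geq\ell_j^{1/j}$. This gives a single datum which belongs to $W^{1,q}$ for all $q<2$, hence to $H^\beta$ for all $\beta<1$, and whose unique evolution is in no $W^{s,p}$, $s>0$, at any positive time.

\section{The stretching mechanism: Proof of Lemma \ref{stretch}}
As long as a trajectory is in $\BB_4$, \eqref{twist} and \eqref{fejer} show that $y$ varies by at most $n(\kappa+1)<P$, and $\varphi$ by at most $n(4P+1)<Q$. This is point $i$.

We now work on one period $[k,k+1]$, with the variable $\sigma=\tau-k-1/2\in[-1/2,1/2]$. Here $F$ stands for $F(\sigma)$. The free twist is removed by setting $\xi=\varphi-\sigma y$, which satisfies
\[
\xi'=\sigma\kappa F\sin\varphi+R_1-\sigma R_2,\qquad\xi|_{\sigma=-1/2}=\xi_k.
\]
By \eqref{fejer}, $|\xi-\xi_k|\lesssim n^{-26}$. Hence $|\varphi-\xi_k|\lesssim n^{-26}+P|\sigma|$ and
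\begin{equation}
\int F\,|\cos\varphi-\cos\xi_k|\,d\sigma\lesssim n^{-24}.\label{phase}
\end{equation}

For two trajectories, $\Delta\xi=\Delta\varphi-\sigma\Delta y$ equals $b_k$ at the beginning of the period and $a_{k+1}$ at its end. Write $\sin(\varphi+\Delta\varphi)-\sin\varphi=c\,\Delta\varphi$, where $|c|\leq1$ and $|c-\cos\varphi|\leq|\Delta\varphi|$. Introduce the weighted distance
\[
N=|\Delta\xi|+\kappa^{-1}|\Delta y|,\qquad\mbox{so that}\quad|\Delta\varphi|\leq(1+\kappa|\sigma|)\,N,\quad|\Delta y|\leq\kappa N.
\]
The box $\BB_4$ is convex, and therefore
\begin{equation}
(\Delta\xi)'=\sigma\kappa F\,c\,\Delta\varphi+O(\kappa\varrho N),\qquad(\Delta y)'=-\kappa F\,c\,\Delta\varphi+O(\kappa\varrho N).\label{diff}
\end{equation}
It follows that
\[
|N'|\lesssim\big[F\,(1+\kappa|\sigma|)^2+\kappa\varrho\big]\,N.
\]
The bracket has integral $O(1)$, so $N$ changes by a bounded factor over the period. At the beginning of the period $N\lesssim|a_k|+|b_k|$, and point $ii$ follows.

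Assume now that $|b_{k+1}|\leq|a_{k+1}|\leq n^{-10}$, and denote $a=a_{k+1}$. Then $|\Delta y(k+1)|=|b_{k+1}-a_{k+1}|\leq2|a|$, so that $N\lesssim|a|$ on the whole period. The first equation in \eqref{diff} gives
\[
|\Delta\xi-a|\lesssim\kappa^2n^{-30}|a|=n^{-22}|a|.
\]
In particular $|b_k|\leq2|a|$. Moreover $|\Delta\varphi-a|\lesssim(n^{-22}+\kappa|\sigma|)\,|a|$. Together with \eqref{fejer} and \eqref{phase}, this yields
\[
\int F\,c\,\Delta\varphi\,d\sigma=a\,\big(\cos\xi_k+O(n^{-22}+|a|)\big)=a\,\big(\cos\xi_k+O(n^{-10})\big).
\]
Integrating the second equation in \eqref{diff}, we get $\Delta y(k)=\kappa\cos(\xi_k)\,a+O(|a|)$. As $a_k=b_k-\Delta y(k)$, point $iii$ is proved.

\section{The Kelvin wave packet: Proof of Lemma \ref{kelvin}}
\subsection{The initial datum}
Put $I=(|x|^2-1)/2$, so that $dx=dI\,d\theta$. The wave is encoded in the holomorphic function $G$ and in the boundary displacement $\eta$,
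\[
G(z)=\frac\kappa{\pi^2M^4}\sum_{|j|<J}(-1)^jc_j\,\Big(\frac{r_*}z\Big)^{M+4j},\qquad\eta(\theta)=2\,\Re\big[e^{i\theta}G'(e^{i\theta})\big].
\]
The function $\eta$ has mean zero and period $\pi/2$. Its frequencies are at most $2M$, and $r_*^{2M}\leq4$. Hence
\begin{equation}
\|\eta\|_{L^\infty}\lesssim\kappa JM^{-3},\qquad\|\eta\|_{L^2}^2\lesssim D:=\kappa^2JM^{-6}=n^{48}M^{-6}.\label{sizeeta}
\end{equation}
Expanding $1/(z-e^{i\theta})$ in powers of $1/z$, one finds
\begin{equation}
\int_0^{2\pi}\frac{\eta(\theta)}{z-e^{i\theta}}\,d\theta=2\pi\,G'(z),\qquad|z|>1.\label{cauchy}
\end{equation}

Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$, with $\chi_0(\cdot)+\chi_0(-\,\cdot)=1$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. We define $\omega_0^n=\omega_0^p+\omega_0^b$. The {\em patch} is
\[
\omega_0^p=\chi_0\big((I-\eta(\theta))/\delta\big).
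\]
The {\em blob} $\omega_0^b$ is the sum of the function
\[
\delta\,\chi(\varphi/Q)\,\chi(y/P)\,(4+y/P)/8,
\]
written in the coordinates \eqref{coord} at $t=0$, and of its three rotations by multiples of $\pi/2$. The patch is supported in $\{|x|\leq1+M^{-2}\}$, away from the blob. All the properties required of $\omega_0^n$, including point $i$, follow directly from these formulas.

For the rest of the proof we use the frame which rotates with angular velocity $1/2$. This does not affect the bound on $V$, and \eqref{coord} now reads $\varphi=M\theta+t/2$. Let $\omega^p$ and $\omega^b$ be the transports of $\omega_0^p$ and $\omega_0^b$ by the flow, and let $\zeta=\omega^p-\mathbf{1}_{B_1}$. The velocity is
\[
u=u^0+K*\zeta+v,\qquad u^0(x)=\frac{ix}2\,\big(|x|^{-2}-1\big)\,\mathbf{1}_{|x|>1},\qquad v=K*\omega^b+V.
\]
Note that $|u^0|\leq|I|$, and that $|v|\lesssim\delta$ on $B_2$. By the choice of $\chi_0$,
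\begin{equation}
\int_{-1/2}^\infty\zeta(0,I,\theta)\,dI=\eta(\theta),\qquad\mbox{and hence}\quad\int\zeta(t)\,dx=0\ \mbox{ for all } t.\label{mean}
\end{equation}

\subsection{The patch and the blob stay apart}
Since $0\leq\omega^p\leq1$, we have $|\zeta|\leq1$ and $\zeta$ has the sign of $I$. Thus
\[
\mathcal D(t):=\int|I|\,|\zeta|\,dx=\int I\,\omega^p\,dx-\int_{B_1}I\,dx.
\]
The moment of inertia of the patch is not changed by its own velocity, nor by the rotation of the frame. So $\mathcal D'=\int\omega^p\,x\cdot v\,dx=O(\delta)$ as long as the patch is in $B_2$. By \eqref{sizeeta}, $\mathcal D(0)\lesssim D$, and $\delta T\leq D$. Therefore $\mathcal D\lesssim D$.

Let $\nu(\theta)=\int|\zeta|\,dI$. The bound $|\zeta|\leq1$ implies $\int|I|\,|\zeta|\,dI\geq\nu^2/4$. Consequently
\begin{equation}
\int|I|\,|\zeta|\,dx\lesssim D,\qquad\|\nu\|_{L^2}\lesssim D^{1/2},\qquad\|\zeta\|_{L^1}\lesssim D^{1/2}.\label{inertia}
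\end{equation}
We deduce that
\begin{equation}
\int\frac{|\zeta(t,w)|}{|z-w|}\,dw\lesssim(MD)^{1/2}\qquad\mbox{for } 1+\frac1{16M}\leq|z|\leq2.\label{potential}
\end{equation}
Indeed, the part of $\zeta$ in $\{|w|\geq1+\frac1{32M}\}$ has mass $O(MD)$ and is bounded by $1$, so it contributes $O((MD)^{1/2})$. For the other $w$, one has $|z-w|\gtrsim M^{-1}+\vartheta$, where $\vartheta\in[0,\pi]$ is the angle between $z$ and $w$. The Cauchy--Schwarz inequality in $\theta$ bounds their contribution by $CM^{1/2}\|\nu\|_{L^2}$.

The field $u^0$ has no radial component. By \eqref{potential}, a particle in the annulus $1+\frac1{16M}\leq|x|\leq2$ has radial speed $O((MD)^{1/2}+\delta)$. During the time $T$, this amounts to a displacement $O(n^{25}M^{-3/2})=o(1/M)$. By a continuity argument, all the above bounds hold on $[0,T]$, together with
\begin{equation}
\mathrm{supp}\,\omega^p(t)\subset\Big\{|x|\leq1+\frac1{8M}\Big\},\qquad\mathrm{supp}\,\omega^b(t)\subset\Big\{1+\frac1{4M}\leq|x|\leq\frac32\Big\}.\label{supports}
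\end{equation}

Next we control the gradient of the field induced by the blob. On the support of the blob, $|\nabla u^0|\lesssim1$, and $|\nabla K*\zeta|\lesssim M(MD)^{1/2}\lesssim1$ by \eqref{potential} and \eqref{supports}. Let $L(t)=\log(e+\delta^{-1}\|\nabla\omega^b(t)\|_{L^\infty})$. The classical logarithmic estimate \cite{MB} states that $\|\nabla K*f\|_{L^\infty}\leq C\log(e+\|\nabla f\|_{L^\infty})$ if $|f|\leq1$ and $f$ is supported in $B_2$. It gives $\|\nabla K*\omega^b\|_{L^\infty}\lesssim\delta L$. Following $\nabla\omega^b$ along the trajectories,
\[
L(t)\leq C\log M+C\int_0^t(1+\delta L)\,dt'.
\]
Since $\delta T\leq1$, we get $L\lesssim T$ and finally
\begin{equation}
\|v(t)\|_{C^1(B_2)}\lesssim M^{-8}.\label{vsmall}
\end{equation}

\subsection{The wave evolves linearly}
Fix $z$ with $1+\frac1{4M}\leq|z|\leq2$. Let $f(w)=1/(z-w)$ and $W(t,z)=\int f\,\zeta(t)\,dw$. In complex notation $K(w)=i/(2\pi\bar w)$, so the conjugate of $K*\zeta(z)$ is $-iW/(2\pi)$. By \eqref{supports}, $f$ is holomorphic near the support of $\omega^p$. As $u^0=0$ on $B_1$,
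\begin{equation}
\partial_tW=\int f'\,u\,\omega^p=\int_{B_1}f'\,K*\zeta+\int f'\,u^0\,\zeta+\int f'\,(K*\zeta)\,\zeta+\int f'\,v\,\omega^p.\label{four}
\end{equation}

The first term is explicit. Put $w^*=w$ if $|w|\leq1$, and $w^*=1/\bar w$ otherwise. Then
\[
\int_{B_1}f'(w')\,K(w'-w)\,dw'=-\frac i2\,\big(f(w^*)-f(0)\big).
\]
For $f(w)=w^m$ this follows by expanding $K$ in a geometric series on $\{|w'|<|w|\}$ and on $\{|w'|>|w|\}$. The general case follows by summation. On the support of $\zeta$, one has $|w-w^*|\leq2|I|$ and $|z-w^*|\gtrsim|z-w|$. Using \eqref{mean}, the first term in \eqref{four} is therefore
\[
-\frac i2\,W+O\Big(\int\frac{|I|\,|\zeta|}{|z-w|^2}\,dw\Big).
\]
The second term is bounded by the same integral, since $|u^0|\leq|I|$. The fourth is $O(\delta M^2)$.

In the third term we use that $K$ is odd, and that
\[
\frac{|f'(w)-f'(w')|}{|w-w'|}\leq\frac1{|z-w|^2\,|z-w'|}+\frac1{|z-w|\,|z-w'|^2}.
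\]
By \eqref{potential}, this term is at most $C\,(MD)^{1/2}\int|\zeta|\,|z-w|^{-2}\,dw$.

At time $0$, \eqref{cauchy} and \eqref{mean} show that $W(0,z)-2\pi G'(z)$ is bounded by $C\int|I|\,|\zeta(0)|\,|z-w|^{-2}\,dw$. Solving \eqref{four}, we conclude that for all $t\leq T$
\begin{equation}
\big|W(t,z)-2\pi e^{-it/2}G'(z)\big|\lesssim\int\frac{g(w)}{|z-w|^2}\,dw+\delta M^2T,\label{linear}
\end{equation}
where
\[
g=|I|\,|\zeta(0)|+\int_0^T\big(|I|+(MD)^{1/2}\big)\,|\zeta(t')|\,dt'.
\]
The function $g$ depends neither on $t$ nor on $z$. It is supported in $\{|w|\leq1+\frac1{8M}\}$, and $\|g\|_{L^1}\lesssim TM^{1/2}D$ by \eqref{inertia}.

A bound on \eqref{linear} uniform in $z$ would not be sufficient. We use instead that the box $\BB_4$ travels along the circle, and so only sees the error on average. Its center is $z_*(\tau)=r_*e^{-i\pi\tau/2}$. Let $U_\tau$ be its neighborhood of radius $\frac1{8M}$. Any $z\in U_\tau$ satisfies $1+\frac1{4M}\leq|z|\leq2$ and $|z-z_*(\tau)|\lesssim Q/M$. For $w$ in the support of $g$ we hence have
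\[
\frac1{|z-w|}\lesssim\frac Q{|z_*(\tau)-w|},\qquad\int_k^{k+1}\frac{d\tau}{|z_*(\tau)-w|^2}\lesssim M.
\]
Define the linear wave and the error by
\[
\psi=\Re\big[e^{-it/2}G\big],\qquad \tilde v=K*\zeta-\nabla^\perp\psi.
\]
The conjugate of $\tilde v$ is $-\frac i{2\pi}(W-2\pi e^{-it/2}G')$, which is holomorphic on $U_\tau$. Cauchy's estimate and \eqref{linear} give
\begin{equation}
\int_k^{k+1}\sup_{\BB_4}\big(M^3|\tilde v|+M^2|\nabla \tilde v|\big)\,d\tau\lesssim M^3\big(Q^2M\,TM^{1/2}D+\delta M^2T\big)\lesssim n^{65}M^{-1/2}\leq n^{-35},\label{average}
\end{equation}
where $\nabla$ is the gradient in $x$.

\subsection{The equation of the particles}
It remains to write $u=u^0+\nabla^\perp\psi+(\tilde v+v)$ in the coordinates $(\tau,\varphi,y)$. Under $u^0$ alone, $\dot\theta=(r^{-2}-1)/2$, which is exactly $d\varphi/d\tau=y$, $dy/d\tau=0$. An additional velocity with polar components $(e_r,e_\theta)$ adds to the right-hand side the vector
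\begin{equation}
\big(\pi M^2r^{-1}e_\theta,\ -\pi^2M^3r^{-3}e_r\big).\label{convert}
\end{equation}
We have $\partial_\varphi=M^{-1}\partial_\theta$ and $\partial_y=-r^3(\pi M^2)^{-1}\partial_r$. So the norm of \eqref{convert} in $C^1(\BB_4)$ is at most $C\sup_{\BB_4}(M^3|e|+M^2|\nabla e|)$. By \eqref{vsmall} and \eqref{average}, the contribution of $e=\tilde v+v$ to $\int_k^{k+1}\varrho\,d\tau$ is $O(n^{-35})$.

For $e=\nabla^\perp\psi$, the vector \eqref{convert} equals $r^{-4}(-\partial_y\Psi,\ \partial_\varphi\Psi)$, with $\Psi=\pi^2M^4\psi$. Put $\lambda=M\log(r/r_*)$. Since $\theta=\varphi/M-\pi\tau/2$ and $t/2=\pi M\tau/2$,
\[
\Psi=\kappa\,\Re\Big[e^{-i\varphi}\sum_{|j|<J}c_j\,e^{2\pi ij(\tau-1/2)}\,\exp\Big(-\lambda-\frac{4j}M\,(\lambda+i\varphi)\Big)\Big].
\]
On $\BB_4$, $\lambda=O(P/M)$, and its first two derivatives in $y$ are $O(1/M)$. The argument of the last exponential is thus $O(JQ/M)$ in $C^2(\BB_4)$, and
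\[
\big\|\Psi-\kappa\,F(\tau-1/2)\cos\varphi\big\|_{C^2(\BB_4)}\lesssim\kappa J^2Q/M\leq n^{-108}.
\]
Finally $r^{-4}=1+O(1/M)$ in $C^1(\BB_4)$, and $\kappa F\leq\kappa J$. The wave therefore contributes
\[
\big(0,\ -\kappa\,F(\tau-1/2)\sin\varphi\big)+O(n^{-108})\qquad\mbox{in } C^1(\BB_4).
\]
Altogether the particles solve \eqref{twist} with $\int_k^{k+1}\varrho\,d\tau\lesssim n^{-35}$. For $n$ large this is a kicked twist, and Lemma \ref{kelvin} is proved.

\end{document}
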